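# Conjugate liftings and the Hodge standard conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be a smooth projective variety of CM-type over a p-adic field, with good reduction X₀. We show that the Hodge conjecture for products of conjugates of X implies the standard conjectures for every variety whose motive is built from that of X₀. Milne's theorem is the case of abelian varieties. Using the recent proof of the Hodge conjecture for products of K3 surfaces, we obtain the standard conjectures for all products of K3 surfaces, in every characteristic and for every ℓ.

1. An inequality for primitive classes
2. Motives of rank one over finite fields
3. The Hodge standard conjecture

References

## Introduction

Let V be a smooth projective variety of dimension n over an algebraically closed field k. Write Aʳ(V) for the ℚ-span of the algebraic classes in H²ʳ(V, ℚ_ℓ(r)). We are concerned with two of the conjectures of Grothendieck (1969).

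- **D(V).** A numerically trivial element of Aʳ(V) is zero.
- **Hdg(V).** Let L be an ample class and let 2r ≤ n. Every nonzero x ∈ Aʳ(V) with L^{n−2r+1}x = 0 satisfies (−1)ʳ∫L^{n−2r}x² > 0.

The second is the Hodge standard conjecture. It follows from Hodge theory in characteristic zero, and from the index theorem for surfaces.

Milne (2002, Theorem 3.3) deduced both statements for abelian varieties from the Hodge conjecture for all complex abelian varieties of CM-type. Ancona (2021) proved the numerical form of Hdg for abelian fourfolds unconditionally, and further cases are in Milne 2022 and Agugliaro 2025. Milne's hypothesis has now been proved in a preprint (OpenAI 2026a; see Milne 2026), so abelian varieties are settled.

Less is known for other varieties. Ito, Ito and Koshikawa (2025) proved the Hodge standard conjecture for the square of a K3 surface, and for higher powers under a condition on the eigenvalues of Frobenius. The difficulty in general is that multiplicative relations among these eigenvalues can give Tate classes that are not Hodge classes on a given lifting.

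In this paper we extend Milne's theorem from abelian varieties to arbitrary varieties of CM-type, and we need the Hodge conjecture only for the conjugates of a single lifting. The terms are defined at the end of the introduction.

**Theorem A.** *Let X be a variety of CM-type over ℚ_p^al with good reduction X₀. Assume the Hodge conjecture for all finite products of Gal(ℚ_p^al/ℚ_p)-conjugates of X. Then D(V) and Hdg(V) hold, for all ℓ ≠ p, for every variety V motivated by X₀.*

Neither V nor its polarization is required to lift to characteristic zero. The Hodge conjecture for products of complex K3 surfaces is the main result of a second preprint (OpenAI 2026b). Combining it with Theorem A gives the following.

**Theorem B.** *Over any algebraically closed field k, and for every ℓ ≠ char(k), all the standard conjectures hold for every finite product of K3 surfaces, and for every variety motivated by such a product.*

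There is no condition on the number of factors, their heights, their Picard numbers, or the characteristic.

Milne works with the Serre group and the Weil number torus, and transports a polarization to a quotient Tannakian category. His proof passes through the Tate conjecture for abelian varieties (Milne 1999). We do not use the Tate conjecture for the products. Instead, we show in Section 2 that a Tate class in a motive of rank one has a *tensor power* that lifts to a Hodge class, on the product of the conjugates of X. This is enough for D.

The idea of comparing several CM liftings of one variety is Milne's. The splitting into pieces of rank one is used for the same purpose by Clozel (1999), and the computation of Hodge types is a form of the Shimura–Taniyama formula.

Taking tensor powers loses signs, so positivity needs a separate argument. We give it in Section 1, where a weak inequality is derived from the Lefschetz theorems on auxiliary varieties. The use of hard Lefschetz on projective bundles to prove positivity goes back to Bloch and Gieseker (1971) and to Fulton and Lazarsfeld (1983).

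We do not prove Hdg(V) for all V. Remark 3.6 says what is missing.

**Notation and conventions.** Varieties are smooth, projective and connected. We write H*(V) for ℓ-adic cohomology, with Tate twists omitted, and we extend its coefficients to ℚ_ℓ^al when convenient. We use the weak Lefschetz theorem and the hard Lefschetz theorem (Deligne 1980).

Put C = ℚ_p^al, let 𝔽 be its residue field, and fix an embedding C → ℂ. Hodge classes on a variety over C are defined using this embedding. Such a variety is *of CM-type* if the Mumford–Tate group of its rational cohomology is a torus. It has *good reduction* if it has a smooth projective model over the integers of a finite extension of ℚ_p.

Motives are taken modulo ℓ-adic homological equivalence. Following Arapura (2006), we say that V is *motivated by* X if h(V) is a direct summand of a finite sum of Tate twists of the motives h(Xʲ), j ≥ 0. This holds, for example, if some power of X maps onto V. The varieties motivated by X are closed under products.

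## 1. An inequality for primitive classes

In this section k is any algebraically closed field.

**Lemma 1.1.** *Let L₁, …, L_m be ample classes on a variety V of dimension n, with 1 ≤ m ≤ n. Then multiplication by L₁⋯L_m is injective on H^{n−m}(V).*

*Proof.* We may take the L_i to be very ample. Let i: Y → V be a smooth complete intersection of classes L₁, …, L_{m−1}. The map in question is the composite

H^{n−m}(V) → H^{n−m}(Y) → H^{n−m+2}(Y) → H^{n+m}(V)

of i*, L_m and i_*. As dim Y = n−m+1, the outer maps are bijective by weak Lefschetz, and the middle map is bijective by hard Lefschetz. ∎

**Lemma 1.2.** *Let Y be a variety of dimension 2b+1, let M be an ample class, and let D be a ℚ-divisor class. Suppose that a nonzero v ∈ H^{2b}(Y, ℚ_ℓ^al) satisfies*

*M²v = 0 and Dv = μMv,*

*where μ lies in an imaginary quadratic field κ ⊂ ℚ_ℓ^al. Then μ ∈ ℚ.*

*Proof.* Suppose not, and embed κ in ℂ. For z = a + a′μ with a, a′ ∈ ℚ, put D_z = aM + a′D. Then D_z v = zMv and D_z D_{z′} v = 0. Since ampleness is an open condition, there is an open sector Ω around the positive real axis such that D_z is ample for all z ∈ κ ∩ Ω.

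Choose N ≥ 2 with ζ = e^{πi/N} ∈ Ω. Consider the N × N matrix with ζ on the diagonal, 1 in the positions (j, j+1) taken modulo N, and 0 elsewhere. Its permanent is ζᴺ + 1 = 0. The permanent is an affine function of the (1,1) entry, and at this matrix the coefficient of that entry is ζ^{N−1} ≠ 0.

Replace each of the other entries by a nearby element of κ ∩ Ω, and then solve for the (1,1) entry. The solution lies in κ and is close to ζ. We obtain a matrix (z_{ij}) with entries in κ ∩ Ω and permanent zero.

The classes L_i = Σ_j pr_j* D_{z_{ij}} are ample on Yᴺ, and

L₁⋯L_N · v^{⊗N} = per(z_{ij}) · (Mv)^{⊗N} = 0.

Now v^{⊗N} is nonzero of degree 2bN = dim Yᴺ − N. This contradicts Lemma 1.1. ∎

**Proposition 1.3.** *Let L be an ample class on a variety V of dimension n, and let 2r ≤ n. If x ∈ Aʳ(V) satisfies L^{n−2r+1}x = 0, then (−1)ʳ∫L^{n−2r}x² ≥ 0.*

*Proof.* The case r = 0 is clear, so let r ≥ 1. We may take L very ample and replace V by a smooth linear section of dimension 2r. By weak Lefschetz the Gysin map is injective in degree 2r+2, so we now have Lx = 0. Write x² = cL^{2r} with c ∈ ℚ, and suppose that (−1)ʳc < 0. We shall construct data contradicting Lemma 1.2. In this proof, algebraic classes are graded by codimension.

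*Step 1: a module of alternating tensors.* The classes 1, L, …, L^{2r}, x form a basis of a ℚ-subalgebra B of H*(V), on which the Poincaré pairing is nondegenerate. Let θ be the automorphism of B that fixes L and sends x to −x. It preserves ∫.

Put Z = V^{r+1}. Inside B^{⊗(r+1)} ⊂ H*(Z), let S be the algebra of symmetric tensors and W the S-module of alternating tensors. The Poincaré pairing is nondegenerate on each of them. The algebra S consists of algebraic classes, and it contains the ample class λ = Σ pr_i* L.

Put b = r(r+1)/2, so that dim Z = 4b. The lowest nonzero degree of W is b, and so the highest is 3b. The space Wᵇ has the basis

u = 1 ∧ L ∧ ⋯ ∧ L^{r−1} ∧ Lʳ,  u′ = 1 ∧ L ∧ ⋯ ∧ L^{r−1} ∧ x.

Put m = 2b, and let β be the form β(w, w′) = ∫λᵐww′ on Wᵇ. Since θu = u and θu′ = −u′, we have β(u, u′) = 0.

For w = w₀ ∧ ⋯ ∧ w_r, expanding the two alternating sums gives

∫_Z e^λ w² = (r+1)! det(∫_V e^L w_i w_j).

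Hence, up to positive factors, β(u, u) = Δ_r and β(u′, u′) = cΔ_{r−1}, where

Δ_s = det(1/(2r−i−j)!)_{0≤i,j≤s}.

Reversing the columns turns Δ_s into the determinant which, multiplied by ((s+1)(2r−s))!, counts the standard tableaux on a rectangle with s+1 rows of length 2r−s. So Δ_s is nonzero with sign (−1)^{s(s+1)/2}. It follows that β(u, u)β(u′, u′) has the sign of (−1)ʳc, which is negative.

*Step 2: a nonreal eigenvalue.* The product uu′ lies in S, and it is nonzero. Indeed, its component with x in the last factor is

± L₁⋯L_r ∏_{i<j≤r}(L_i − L_j)² ⊗ x,

where L_i = pr_i* L, and this polynomial has degree at most 2r−1 in each L_i.

Hence there is an a ∈ Sᵐ with ∫auu′ ≠ 0. Since θ(uu′) = −uu′, we may take θa = −a. Then ∫au² = ∫au′² = 0.

Define an endomorphism T of Wᵇ by β(Tw, w′) = ∫aww′. Then T² is the scalar

(∫auu′)² / (β(u, u)β(u′, u′)),

which is a negative rational number. So T has an eigenvector v over ℚ_ℓ^al whose eigenvalue μ generates an imaginary quadratic field κ. The pairing of Wᵇ with W^{3b} is perfect, and therefore

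(1)  av = μλᵐv, and λᵐv ≠ 0.

*Step 3: a projective bundle.* The Chern character identifies K₀(Z)_ℚ with the rational Chow ring. So there are vector bundles F₁, F₂ and an integer N > 0 with ch F₁ − ch F₂ = Na.

For t large there is an exact sequence 0 → F₃ → O(−tλ)^{⊕e} → F₂ → 0. The bundle F = (F₁ ⊕ F₃)(tλ) has rank e, and

ch F = e + Na·exp(tλ).

Thus all Chern classes of F lie in S, those of degrees 1, …, m−1 vanish, and c_m(F) is a nonzero rational multiple of a.

Let π: P → Z be the projective bundle of F, with relatively ample tautological class h. Then

π_* h^{e−1} = 1,  π_* h^{e−1+i} = 0 for 0 < i < m,  π_* h^{e−1+m} = N′a,

with N′ ∈ ℚ^×. The subspace W′ = ⊕_{i<e} hⁱW of H*(P) is stable under λ and h. Its part of highest degree is h^{e−1}W^{3b}, and π_* is injective on this part.

Put m′ = m+e−1. For a form f(λ, h) of degree m′, equation (1) gives

(2)  f(λ, h)v = δ(f) h^{e−1}λᵐv,

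where δ(f) is the coefficient of λᵐh^{e−1} in f plus N′μ times the coefficient of h^{m′}.

*Step 4: a complete intersection.* Choose t′ > 0 such that M = h + t′λ is ample. Let Y ⊂ P be a smooth complete intersection of m′−1 divisors in a multiple of M. Then dim Y = 2b+1. By weak Lefschetz, v|_Y ≠ 0, and the Gysin map from Y to P is injective on H^j(Y) for j > 2b+1.

The class M^{m′+1}v is zero, because its degree exceeds the highest degree of W′. Hence M²v|_Y = 0.

Next, δ(M^{m′−1}λ) is a nonzero rational number, whereas δ(M^{m′}) lies in κ but not in ℚ. By (2),

λv|_Y = (δ(M^{m′−1}λ)/δ(M^{m′})) · Mv|_Y.

The scalar lies in κ but not in ℚ, contrary to Lemma 1.2. ∎

**Corollary 1.4.** *For every variety V, D(V) implies Hdg(V).*

*Proof.* Assume D(V). Then Aʳ(V) and A^{n−r}(V) are finite-dimensional and dual to each other. So, for 2r ≤ n, the injection L^{n−2r}: Aʳ(V) → A^{n−r}(V) is bijective, and the form ∫L^{n−2r}xy on Aʳ(V) is nondegenerate.

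Bijectivity in codimension r−1 shows that Aʳ(V) is the orthogonal sum of its primitive part and LA^{r−1}(V). The form is therefore nondegenerate on the primitive part. By Proposition 1.3, (−1)ʳ times the form is positive semidefinite there, and so it is positive definite. ∎

## 2. Motives of rank one over finite fields

Throughout this section, X satisfies the hypotheses of Theorem A, and V is a power of X.

Let Λ be the algebraic closure of ℚ in ℚ_ℓ^al. We use motives with coefficients in Λ, whose morphisms are the Λ-linear combinations of algebraic classes in ℚ_ℓ^al-cohomology. In particular End(**1**) = Λ. Specialization of cycles (Fulton 1998, §20.3) gives a tensor functor 𝓛 ↦ 𝓛₀ from the motives of varieties over C with good reduction to motives over 𝔽.

The Mumford–Tate group of X is a torus, so it acts diagonally on H²ʳ(V_ℂ, ℚ) ⊗ Λ. The projectors onto the lines of an eigenbasis commute with it, and so they are Λ-combinations of Hodge classes on V × V. By hypothesis they are algebraic. Thus H²ʳ(V) is the direct sum of the realizations of motives

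𝓛 = (V, e, r)

of rank one, where e is an idempotent correspondence acting as zero outside degree 2r.

Fix one such 𝓛. Its idempotent has coefficients in a number field E ⊂ Λ. Choose a finite Galois extension K of ℚ_p over which V, a smooth projective model of V, and the cycles occurring in e are all defined. Let 𝔽_q be the residue field of K, with q = p^f. Put Γ = Gal(K/ℚ_p) and n = [K : ℚ_p].

For d ∈ Γ we have the conjugate motive d𝓛 = (dV, de, r). Here d acts on the varieties and cycles, and not on the coefficients. Define

𝓝 = ⊗_{d∈Γ} d𝓛.

This is a motive of rank one, cut out on the product Q = ∏_d dV of conjugates of X.

**Lemma 2.1.** *The variety Q has good reduction, and 𝓝₀ ≅ 𝓛₀^{⊗n}.*

*Proof.* Each d preserves the ring of integers of K, and acts on 𝔽_q as the pᵃ-th power map for some a ≥ 0. So dV has good reduction, with special fibre the Frobenius twist V₀^{(pᵃ)}, and (de)₀ is the corresponding twist of e₀.

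Let Φ: V₀ → V₀^{(pᵃ)} be the relative Frobenius morphism, and let s = dim V. Then Φ* is an isomorphism of motives, with inverse p^{−as}Φ_*. The pullback by Φ × Φ of the twist of a cycle of codimension s is p^{as} times that cycle. Hence Φ* carries (de)₀ to e₀, and (d𝓛)₀ ≅ 𝓛₀. ∎

**Lemma 2.2.** *Suppose that the Frobenius endomorphism over 𝔽_q acts as qʳ on the line e₀H²ʳ(V₀). Then 𝓝 has Hodge type (0,0) for every embedding of E in ℂ.*

*Proof.* Let K₀ be the maximal unramified subfield of K. By p-adic Hodge theory (Tsuji 1999), H²ʳ_crys(V₀) ⊗ ℚ is a weakly admissible filtered φ-module, the filtration being the Hodge filtration under the comparison with H²ʳ_dR(V/K). This comparison is compatible with specialization of cycles (Berthelot and Ogus 1983; Gillet and Messing 1987).

Therefore e cuts out a weakly admissible direct summand M of H²ʳ_crys(V₀) ⊗ E, free of rank one over K₀ ⊗_ℚ E. The trace of the composite of e₀ with Frobenius is an E-linear combination of intersection numbers, and so it is the same in ℓ-adic and crystalline cohomology. Hence φ^f acts on M as qʳ.

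For d ∈ Γ and an embedding ι: E → C, the idempotent ι(de) cuts out a line in H²ʳ_dR(dV/C). Let h(d, ι) be the integer at which the Hodge filtration on this line jumps. By transport of structure,

(3)  h(τd, τι) = h(d, ι) for all τ ∈ Gal(C/ℚ_p).

Fix ι, let I be its orbit under Gal(C/ℚ_p), and put g = |I|. The orbit corresponds to a factor of E ⊗ ℚ_p, and hence to a direct summand of M of dimension g over K₀. The Newton number of this summand is gr, and its Hodge number is Σ_{ι′∈I} h(1, ι′). Weak admissibility says that they are equal.

By (3), the sum of h(d, ι′) over Γ × I can be computed in two ways:

g Σ_{d∈Γ} h(d, ι) = n Σ_{ι′∈I} h(1, ι′) = ngr.

Thus Σ_d h(d, ι) = nr. The ι-component of the line in H^{2nr}(Q) that defines 𝓝 therefore has Hodge type (nr, nr), which becomes (0,0) after the Tate twist. Finally, every embedding of E in ℂ factors through our fixed embedding of C. ∎

**Proposition 2.3.** *Under the hypothesis of Lemma 2.2, 𝓛₀^{⊗n} ≅ **1**.*

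*Proof.* Let γ be a nonzero element of the E-line in H^{2nr}(Q_ℂ, ℚ) ⊗ E cut out by 𝓝. Write γ = Σ γ_i ⊗ a_i, where the a_i form a ℚ-basis of E.

By Lemma 2.2, Σ ι(a_i)γ_i has type (nr, nr) for every ι: E → ℂ. The matrix (ι(a_i)) is invertible, so each γ_i is a Hodge class. By hypothesis each γ_i is algebraic, and so γ is a nonzero morphism **1** → 𝓝.

The dual of 𝓝 is also cut out on Q, and it also has type (0,0). The same argument gives a nonzero morphism 𝓝 → **1**. Since the realizations are one-dimensional, the two morphisms are mutually inverse up to a nonzero element of Λ. Thus 𝓝 ≅ **1**. Now specialize and apply Lemma 2.1. ∎

**Theorem 2.4.** *The conjecture D holds for every power of X₀.*

*Proof.* Let x ∈ Aʳ(V₀) be nonzero. For one of the motives 𝓛 = (V, e, r) above, the class ξ = e₀x is nonzero. We view it as a morphism **1** → 𝓛₀.

Enlarge K so that x is represented by a cycle over 𝔽_q. Frobenius then acts as qʳ on x. It commutes with e₀, so it also acts as qʳ on ξ, which spans e₀H²ʳ(V₀). By Proposition 2.3 there is an isomorphism α: 𝓛₀^{⊗n} → **1**.

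The element α ∘ ξ^{⊗n} of Λ is nonzero, because its realization is nonzero. Hence the morphism

η = α ∘ (id ⊗ ξ^{⊗(n−1)}): 𝓛₀ → **1**

satisfies η ∘ ξ ≠ 0. The composite of η with the projection h(V₀)(r) → 𝓛₀ is a Λ-combination of algebraic classes on V₀ whose pairing with x is nonzero. So x is not numerically trivial. ∎

## 3. The Hodge standard conjecture

**Lemma 3.1.** *Let Y be a variety over an algebraically closed field, and suppose that D holds for all powers of Y. Then all the standard conjectures hold for every variety V motivated by Y.*

*Proof.* There is an algebraic correspondence embedding H*(V) in a sum of cohomology groups of powers of Y. Correspondences preserve numerical triviality, so D(V) holds. The same applies to V × V.

The Lefschetz and Künneth conjectures for V follow from D(V × V) (Kleiman 1994, §§4–5). Corollary 1.4 gives Hdg(V). ∎

*Proof of Theorem A.* Apply Theorem 2.4 and Lemma 3.1 with Y = X₀. ∎

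To apply Theorem A to K3 surfaces, we use three results.

- **(K1)** A K3 surface of finite height over 𝔽 is the reduction of a projective K3 surface with complex multiplication over a number field (Ito, Ito and Koshikawa 2021, Theorem 1.1 and §9).
- **(K2)** A supersingular K3 surface over 𝔽 has Picard number 22. This is the Tate conjecture for such surfaces (Madapusi Pera 2015; for p = 2, Kim and Madapusi Pera 2016, and Ito, Ito and Koshikawa 2021).
- **(K3)** On a finite product of projective complex K3 surfaces, every rational Hodge class is algebraic (OpenAI 2026b).

**Proposition 3.2.** *The conjectures D and Hdg hold for every finite product of K3 surfaces over 𝔽.*

*Proof.* Let V = S₁ × ⋯ × S_m. By (K2), the motive of a supersingular factor is a sum of Tate motives. For each of the other factors choose a lifting as in (K1), and regard it as a variety over C.

These liftings are of CM-type for our fixed embedding C → ℂ. Indeed, a complex K3 surface is of CM-type if and only if its transcendental Hodge structure has dimension one over its field of Hodge endomorphisms (Zarhin 1983). These endomorphisms are algebraic by (K3), so the condition is preserved by conjugation.

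Let X be the product of the liftings. It is of CM-type and has good reduction, and V is motivated by X₀. A product of conjugates of X is a product of K3 surfaces, and so it satisfies the Hodge conjecture by (K3). Theorem A now applies. ∎

*Proof of Theorem B.* Let V be a product of K3 surfaces over k. We first prove Hdg(V). In characteristic zero it follows from Hodge theory, so let k have characteristic p.

Given an ample class L and a nonzero primitive algebraic class x, spread out the factors of V, the class L, and a cycle representing x over a finitely generated 𝔽-algebra. We may arrange that the factors are smooth families of K3 surfaces and that L is relatively ample.

Specialize at a closed point. The specialization map is an isomorphism of cohomology rings, and it preserves algebraic classes and intersection numbers. So x specializes to a nonzero primitive algebraic class on a product of K3 surfaces over 𝔽. Proposition 3.2 gives the required inequality.

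The Lefschetz standard conjecture holds for surfaces and is stable under products (Kleiman 1968). Together with Hdg(V), it implies D(V) (Kleiman 1994, §5). Every power of V is again a product of K3 surfaces, so Lemma 3.1 completes the proof. ∎

**Corollary 3.3.** *In every characteristic, the standard conjectures hold for all products of Hilbert schemes of points on K3 surfaces. They also hold for every variety that is the image of a product of K3 surfaces under a surjective morphism.*

*Proof.* These varieties are motivated by products of K3 surfaces. For Hilbert schemes this is proved by de Cataldo and Migliorini (2002). ∎

**Remark 3.4.** Theorem A contains Milne's theorem. An abelian variety A over 𝔽 is isogenous to the reduction of an abelian variety X of CM-type (Tate 1968), and is therefore motivated by X₀. So D and Hdg hold for the powers of A as soon as the Hodge conjecture holds for the products of the local conjugates of this one X. The specialization argument above then treats arbitrary fields.

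By OpenAI 2026a and Lemma 3.1, the standard conjectures hold for every variety motivated by an abelian variety, whether or not it lifts to characteristic zero. Theorem A also applies to products of K3 surfaces with abelian varieties, provided that the Hodge conjecture holds for the products of their conjugate CM liftings. That mixed case is not among the two results on the Hodge conjecture used here.

**Remark 3.5.** The proof does not give the Tate conjecture for the powers of X₀. By Proposition 2.3, every Tate class on such a power is a sum of classes each of which has an exterior power ξ^{⊗n} that is a ℚ_ℓ^al-combination of algebraic classes. We have not shown that ξ itself is one. This ambiguity does not affect D, and Section 1 prevents it from affecting the signs.

**Remark 3.6.** The statement one would most like is Hdg(V) for every smooth projective V. Proposition 1.3 gives the weak inequality in that generality, and by Corollary 1.4 it would be enough to prove D(V). Our proof of D uses a decomposition into motives of rank one that exists already in characteristic zero, and we do not know how to dispense with it.
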